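# Strong approximation for varieties with a group action and nilpotent stabilizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected semisimple group over a number field $k$ which satisfies strong approximation, and let $F\subset G(k)$ be a finite nilpotent subgroup. We prove:

(i) every smooth $G$-variety containing $G/F$ as an open orbit satisfies strong approximation with étale Brauer–Manin condition;

(ii) the strong Grunwald conjecture of Loughran and Santens holds for every finite nilpotent group over every number field.

The proof replaces each prime with unwanted inertia by a set of primes whose higher linking invariants are controlled.

## 1. Introduction

Let $k$ be a number field, $\mathbf A_k$ its ring of adèles and $X$ a smooth $k$-variety. Write $X(\mathbf A_k)_\bullet$ for the adelic space with each archimedean factor replaced by its set of connected components. An adelic point lies in $X(\mathbf A_k)^{\text{ét},\mathrm{Br}}$ if, for every torsor $Y\to X$ under a finite $k$-group, it lifts to a point of some twist $Y'$ orthogonal to $\mathrm{Br}(Y')$.

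**Definition 1.1.** We say that $X$ satisfies *strong approximation with étale Brauer–Manin condition off* a finite set of places $S$ if $X(k)$ is dense in the projection of $X(\mathbf A_k)^{\text{ét},\mathrm{Br}}$ away from $S$.

Cao [C] showed that the Brauer group controls strong approximation on smooth varieties having an open orbit with connected stabilizer under a connected linear group. This raises two questions.

**Question 1.2.** What happens when the stabilizer is not connected?

Suppose that the open orbit is $G/F$, with $F$ finite. A rational point gives a homomorphism from the Galois group of $k$ to $F$. Integrality on $X$ restricts its inertia and decomposition groups at almost every prime.

Let $C\subset F$ be a generating set, stable under conjugation and under the cyclotomic action. Let $\mathcal L_v(C)$ be the set of classes of tame local homomorphisms sending the standard generator of inertia into $C\cup\{1\}$. The classes in $\mathrm{Br}(BF)$ which vanish on $\mathcal L_v(C)$ for almost all $v$ form the partially unramified Brauer group $\mathrm{Br}_C(BF)$ of [LS1].

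**Question 1.3.** Is $\mathrm{Br}_C(BF)$ the only obstruction to finding an $F$-extension with finitely many prescribed completions and all other inertia in $C$?

The strong Grunwald conjecture [LS2, Conj. 8.6] predicts that it is. Our main results, proved in §6, are as follows.

**Theorem 1.4.** *Let $G$ be a simply connected semisimple $k$-group and $F\subset G(k)$ a finite nilpotent subgroup. Let $X$ be a smooth geometrically integral $G$-variety with an open orbit isomorphic to $G/F$. Let $S$ be a finite set of places such that $\prod_{v\in S}G'(k_v)$ is noncompact for every simple factor $G'$ of $G$.*

*(1) The variety $X$ satisfies strong approximation with étale Brauer–Manin condition off $S$.*

*(2) If $S$ consists of archimedean places, then $X(k)$ is dense in $X(\mathbf A_k)_\bullet^{\text{ét},\mathrm{Br}}$.*

**Theorem 1.5.** *Let $F$ be a finite nilpotent group and $C$ as above. Let $\rho_v\in H^1(k_v,F)$ be a family, lying in $\mathcal L_v(C)$ for almost all $v$ and orthogonal to $\mathrm{Br}_C(BF)$. For every sufficiently large finite set $S$, there is a Galois extension of $k$ with group $F$ which induces $\rho_v$ for $v\in S$ and lies in $\mathcal L_v(C)$ for $v\notin S$.*

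Theorem 1.4 was known in the two extreme cases:

(i) $X=G/F$, where no ramification is allowed (Demeio [D1], for any stabilizer);

(ii) $X$ proper, where all ramification is allowed (Harpaz and Wittenberg [HW] for supersolvable groups, and Demeio [D2] for solvable groups).

Case (ii) is Theorem 1.5 for $C=F$. Those constructions, like the classical ones of Scholz, Reichardt and Shafarevich, add ramification in every layer of $F$. Here $C$ may miss $[F,F]$ altogether. For example, take $F=(\mathbb Z/2^a)^r\rtimes\{\pm1\}$ and let $C$ be the nontrivial coset. The problem is then to find abelian extensions, unramified outside $S$ and with prescribed local behaviour, of quadratic extensions of $k$.

We do not answer Questions 1.2 and 1.3 for all stabilizers. A positive answer for all finite groups would solve the inverse Galois problem. Already for $(\mathbb Z/3)^r\rtimes\{\pm1\}$ it would show that class groups of quadratic fields have unbounded $3$-rank.

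Several ideas come from earlier work. Section 3 adapts the cyclic descent of [HW] and Harari's formal lemma [H]. Killing obstructions by specializing a larger free group is Shafarevich's idea [NSW, IX.6]. Milnor invariants of primes were studied by Morishita [Mo], and Smith [Sm] combined higher symbols with Ramsey arguments. The three trees in Lemma 5.5 are suggested by the theory of Sato–Levine invariants [CST].

The paper is organized as follows. Section 2 collects preliminaries. In §3 we meet the local conditions, at the cost of extra primes with arbitrary inertia and trivial Frobenius. In §4 we construct sets of primes with prescribed multilinear linking invariants. In §5 we use them to solve embedding problems with free nilpotent kernel. This removes the extra primes, and §6 deduces the theorems.

**Conventions and notation.** Put $\Gamma_k=\mathrm{Gal}(\bar k/k)$, and let $\Gamma_T$ be its largest quotient unramified outside $T$. Fix compatible roots of unity in $\bar k$. Each place comes with a chosen extension to $\bar k$, with decomposition group $\Gamma_v$. At a prime $q$, let $\tau_q$ be the standard generator of tame inertia and $\varphi_q$ a chosen Frobenius lift. "Split" means totally split.

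For a finite module $Z$, put $Z^*=\mathrm{Hom}(Z,\bar k^\times)$, and let $Z_\natural$ be the group of coinvariants of $Z(-1)$. If $mZ=0$, $\Gamma_q$ acts trivially and $\mathrm Nq\equiv1\bmod 2m$, we normalize the sign of the local pairing so that
$$\langle a,z\rangle_q=a(\varphi_q)(z(\tau_q))-a(\tau_q)(z(\varphi_q)).$$

## 2. Preliminaries on duality and free nilpotent groups

Throughout this section $K/k$ is a finite Galois extension with group $\Gamma$.

### 2.1. Duality

Let $T$ be a finite set of places containing the archimedean places, those dividing $|Z|$ and those where the data ramify. We use three standard facts [Mi, I.4 and II.3].

**(PT)** A family $(z_v)_{v\in T}$ of local classes comes from $H^1(\Gamma_T,Z)$ if and only if it is orthogonal to $H^1(\Gamma_T,Z^*)$.

**(Ob)** An embedding problem with kernel $Z$, together with local solutions at $T$, has an obstruction in compactly supported $H^2$, that is, a character $o$ of $H^1(\Gamma_T,Z^*)$. It vanishes exactly when a solution on $\Gamma_T$ induces the local ones up to $Z$-conjugacy. It is functorial, and twisting the local solutions by $(z_v)$ adds $\sum\langle\,\cdot\,,z_v\rangle_v$.

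**(Rec)** The local obstructions of an embedding problem with kernel $Z$ sum to zero in $Z_\natural$.

### 2.2. Free nilpotent groups

For a finite index set $I$, let $\mathcal N$ be the free group on symbols $x_{\gamma,i}$ with $\gamma\in\Gamma$ and $i\in I$. The group $\Gamma$ permutes them. Put $x_i=x_{1,i}$. Let $V=\bigoplus V_i$ be the abelianization of $\mathcal N$, and let $L$ be the free Lie ring on $V$.

We write $L_n$ for the part of degree $n$, and $L_d$ for the part of multidegree $d\in\mathbb N^I$. We identify subsets of $I$ with multilinear multidegrees.

Fix $c\ge1$ and an even integer $m_c$. Put $m_r=(c+1)!\,m_{r+1}$ for $1\le r<c$, and $m_0=4m_1$. **From now on $K$ contains $\mu_{m_0}$.**

Let $\Delta$ be a downward closed set of multidegrees of degree at most $c$. In the tensor algebra of $V$, discard the multidegrees outside $\Delta$ and reduce each positive degree $r$ modulo $m_r$. Let $\mathcal N_\Delta$ be the image of $\mathcal N$ under the Magnus map $x\mapsto1+X$, and write $u^d$ for the components of an element $u$. If $\Delta$ consists of all $d$ with $|d|\le n$, we write $\mathcal N_n$.

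**Lemma 2.1.** *The group $\mathcal N_\Delta$ is killed by $m_1$. Deleting a maximal element $d$ of $\Delta$ gives a quotient with central kernel $L_d/m_{|d|}$.*

*Proof.* The integer $m_{r+1}$ divides $\binom{m_r}{j}$ for $1\le j\le c+1$. Hence the $m_r$-th power of an element of weight $\ge r$ maps to $1$. Write an element as a product of powers of basic commutators. Inspecting the lowest weight shows that it maps to $1$ exactly when, for each basic commutator of multidegree $d\in\Delta$, its exponent is divisible by $m_{|d|}$. ∎

The same description of the layers holds for the moduli $(m_1,\dots,m_n,m_n)$ when $n\geq2$, and for $(2m_1,m_1)$. These groups are killed by $2m_1$.

Maps of index sets induce equivariant homomorphisms which are linear on components. So does the deletion of indices.

**Lemma 2.2.** *Let $\sigma\in\Gamma$ be an involution, and let $z\in L_n/m_n$ satisfy $\sigma z=-z$. Then $z\sigma$ is $\mathcal N_n$-conjugate to $\sigma$ in $\mathcal N_n\rtimes\Gamma$.*

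*Proof.* The $\sigma$-lattice $L_n$ is a sum of $a$ trivial, $b$ sign and some regular lattices. By Brandt's trace formula,
$$a-b=\frac1n\sum_{e\mid n,\ e\text{ even}}\mu(e)\,(\operatorname{rk}V)^{n/e}.$$
Bryant and Stöhr [BS] proved that, for $\sigma$-free $V$, the number $a+b$ of one-dimensional summands of $L_n/2$ is the negative of this sum. So $a=0$, and $H^2(\langle\sigma\rangle,L_n)=0$ for every $n$.

The class of $z$ therefore comes from $H^1(\langle\sigma\rangle,L_n)$, and then lifts to the pronilpotent completion of $\mathcal N$. Its odd part is trivial. Its $2$-part gives an involution in the free pro-$2$ product of $\langle\sigma\rangle$ with a free pro-$2$ group. Such an involution is conjugate to $\sigma$ [HR]. ∎

### 2.3. Trees

Let $D_n$ be the kernel of the surjective bracket map $V\otimes L_n\to L_{n+1}$. Joining the roots of two Lie monomials $A,B$ of total degree $n+1$ gives a trivalent tree. It defines an element $\langle A,B\rangle\in D_n$: the sum over its leaves $x$ of $x$ tensored with the monomial obtained by rooting at $x$. We call such elements *trees*. One has $\langle A,A\rangle=2h(A)$ for an element $h(A)\in D_n$.

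**(T1)** The group $D_n$ is generated by trees and the elements $h(A)$ ([L], [CST]).

Modulo trees, $h$ is additive and killed by $2$. In a multidegree having an odd entry, trees suffice.

For $e\subset I$ with $|e|\geq 2$, put $m=m_{|e|-1}$. Define the *label group*
$$\mathcal D_e=\ker\Big(\bigoplus_{j\in e}L_{e\smallsetminus j}/m\longrightarrow(L_e/m)_\natural\Big),\qquad (z_j)\mapsto\sum[x_j,z_j].$$
Here we identify $(V_j\otimes L/m)_\natural$ with $L/m$ through $x_j\otimes z\leftrightarrow z$.

**(T2)** The group $\mathcal D_e$ projects isomorphically onto each summand, and is generated by trees.

Indeed, for $j_0\in e$, the monomials $[y_1,[y_2,\dots]]$ ending in a generator of $V_{j_0}$ form a basis of $L_e$. Thus $\bigoplus_{j\ne j_0}V_j\otimes L_{e\smallsetminus j}\to L_e$ is an isomorphism.

Suppose that each index of a set $J$ carries a nonempty set of primes. A *label* on $e\subset J$ assigns an element of $\mathcal D_e$ to each choice of one prime per index of $e$. Its *contribution* at a prime $q$ of index $j$ is the sum of the $j$-components over the choices containing $q$.

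**Lemma 2.3.** *Let $\pi:J\to I$ be a map, and let $J_0\subset J$ meet every fibre in at least $r+2$ indices. Let elements $z_q\in L_r/m_r$, formed on $I$, be given at the primes. Suppose that $\sum x_{\pi(q)}\otimes z_q$ is a sum of trees in $(V\otimes L_r/m_r)_\natural$. Then $(z_q)$ is the image under $\pi$ of the contributions of labels on $(r+1)$-sets having at most one index outside $J_0$.*

*Proof.* Suppose $\pi(q)=\pi(q')$, and let $z$ be a monomial. Write $z$ on $r$ further distinct indices of $J_0$. Use the resulting tree with its root at $q$, and its negative with the root at $q'$. The contributions are $z$ at $q$ and $-z$ at $q'$, and they cancel elsewhere.

Hence only the total matters. Any tree can be written on distinct indices of $J_0$. ∎

### 2.4. Ramsey's theorem for structures

A *structure* is a finite ordered set whose subsets of bounded size carry values in fixed finite sets. We use the theorem of Nešetřil and Rödl [NR].

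**(NR)** Given a structure $A$ and a finite set of colours, there is a structure $B$ with the following property. For every colouring of its subsets of bounded size, $B$ contains an induced copy of $A$ in which isomorphic subsets have the same colour.

Taking for $A$ a disjoint union, we obtain copies of finitely many structures with a single colouring rule. We may therefore choose among them *after* learning that rule.

## 3. Lifts with pure ramification

Throughout this section $F$ is a finite group and $N$ is a nilpotent normal subgroup. We assume that $N$ has a filtration by normal subgroups of $F$ with quotients of prime order. This is automatic if $F$ is nilpotent.

Fix $\bar\rho:\Gamma_k\to F/N$. Lifts of $\bar\rho$, local or global, are taken up to $N$-conjugacy. They are the sections of $E=F\times_{F/N}\Gamma_k$. Let $\mu$ be the group of roots of unity of order dividing a power of $|F|$. A class in $H^2(E,\mu)$ has an invariant at each local lift. An *adelic lift* is a family of local lifts, almost all unramified.

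Let $k_1/k$ be a finite Galois extension trivializing $\bar\rho$. At a prime $v$ split in $k_1$, a lift is *pure* if it is tame and kills some Frobenius lift. Its *type* is the image of $\tau_v$.

The subgroups $N$ and $\Gamma_{k_1(\mu)}$ of $E$ commute. So each $b\in H^2(E,\mu)$ defines a commutator pairing $\kappa_b$ between them. Put $B(k_1)=\{b:\kappa_b=0\}$.

**Lemma 3.1.** *(1) The group $B(k_1)$ is finite modulo $H^2(k,\mu)$.*

*(2) Let $C$ generate $N$. If $b$ vanishes on the pure lifts of type in $C$ at almost all primes split in $k_1$, then $b\in B(k_1)$.*

*Proof.* Put $\Lambda=\mathrm{Gal}(k_1(\mu)/k)$. Consider the complex of $\Lambda$-modules $\mathcal C=\tau_{\ge1}R\Gamma(N,\mu)$. For every profinite group $\Pi$ over $\Lambda$ there is an exact sequence
$$H^2(\Pi,\mu)\to H^2(F\times_{F/N}\Pi,\mu)\to H^2(\Pi,\mathcal C)\to H^3(\Pi,\mu).\tag{3.1}$$
Hochschild–Serre gives an exact sequence
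$$H^2(\Lambda,\mathcal C)\to H^2(k,\mathcal C)\to\mathrm{Hom}(\Gamma_{k_1(\mu)},\mathrm{Hom}(N,\mu)).\tag{3.2}$$
The last map computes $\kappa$. The first group is finite, as $\Lambda$ is topologically finitely generated. This proves (1).

Suppose $\kappa_b(y,g)\ne0$ with $y\in C$. For $\varphi_v$ close to $g$, the lift $\tau_v\mapsto y$, $\varphi_v\mapsto1$ has invariant $\pm\kappa_b(y,g)$. Chebotarev's theorem gives (2). ∎

**Lemma 3.2.** *Let $\mathcal L_v$ be sets of local lifts, containing the unramified ones for almost all $v$. Let $B\subset H^2(E,\mu)$ be a finite subgroup. Suppose that an adelic lift is orthogonal to those $b\in B$ which vanish on almost all $\mathcal L_v$. Then it becomes orthogonal to $B$ after changes, within the $\mathcal L_v$, at finitely many places outside any given finite set.*

*Proof.* Consider the characters of $B$ given by elements of $\mathcal L_v$ for infinitely many $v$. They generate the annihilator of the indicated subgroup. ∎

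**Proposition 3.3.** *Let $(\rho_v)$ be an adelic lift orthogonal to $B(k_1)$ and unramified outside a finite set $S$. There is a global lift inducing $\rho_v$ on $S$, whose other ramified primes are split in $k_1$ and pure.*

*Proof.* We use induction on $|N|$. Let $N_1\subset N$ be the next term of the filtration, of prime index $p$.

*Step 1. A family of lifts modulo $N_1$.* The extension $E/N_1$ splits everywhere locally. Its kernel has prime order, so it splits.

Write $N/N_1=A/p$, where $A$ is $\mathbb Z_p(1)$ twisted by a character of order dividing $p-1$. Put
$$\Pi=A\rtimes\Gamma_k\to E/N_1,\qquad Y=F\times_{F/N_1}\Pi.$$
For number fields, $H^3(\cdot,\mu)$ and $H^2(\cdot,\mathbb Q/\mathbb Z)$ vanish. Hence $H^3(\Pi,\mu)=0$.

A cocycle $t:\Gamma_k\to A$ gives a section of $\Pi$, and so a map $\bar\rho_t:\Gamma_k\to F/N_1$. Let $k_t$ be the compositum of its field with $k_1$. Let $\Lambda_1$ be the image of $\Pi$ in $F/N_1\times\mathrm{Gal}(k_1(\mu)/k)$.

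Apply (3.1) and (3.2) to $N_1$ and $\Lambda_1$. They give a finite group $B_1\subset H^2(Y,\mu)$, independent of $t$, whose pullback contains $B(k_t)$ modulo constants whenever the section maps onto $\Lambda_1$.

The classes of $B_1$ come from a finite quotient $Y_0$ of $Y$, with coefficients in some $\mu_l$. Choose $a\geq1$ such that $p^aA$ dies in $Y_0$. Choose a finite Galois extension $k_2\supset k_1$ such that:

- $k_2$ splits $A/p^a$ and contains the roots of unity of order $2p^al|F||Y_0|$;
- on $\Gamma_{k_2}$ the zero section is trivial in $F/N_1$, and its lift to $Y$ with $F$-component $1$ is trivial in $Y_0$.

Each $\psi\in H^1(k_2/k,(A/p^a)^*)$ defines a class on $\Pi$ whose value at $t$ is $\psi\cup t$. Let $B_2$ be generated by these classes and $B_1$.

*Step 2. Descent.* The kernel $pA$ of $Y\to E$ is isomorphic to $\mathbb Z_p$. So there is an exact sequence
$$H^2(E,\mu)\to H^2(Y,\mu)\xrightarrow{\ \partial\ }H^1(E,\mathrm{Hom}(pA,\mu)).$$
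By Lemmas 3.1 and 3.2, after introducing finitely many pure lifts outside $S$, we may assume that $(\rho_v)$ is orthogonal to preimages of $B_2\cap\ker\partial$. By Chebotarev's theorem, we may also change some distant unramified $\rho_v$ so that every nonzero element of $\partial B_2$ has a nonzero local pullback.

Lift the $\rho_v$ to sections $(\rho_v,t_v)$ of $Y$, almost all unramified. This is possible by Kummer theory. Twisting by $u_v\in H^1(k_v,pA)$ changes the invariant of $b$ by $\pm\rho_v^*(\partial b)\cup u_v$. By local duality we can therefore make these sections orthogonal to $B_2$.

Enlarge $S$ to contain the archimedean places, those dividing $|F|$ and all ramification of the data.

*Step 3. One more prime.* The character $\psi\mapsto\sum_{v\in S}\langle\psi,t_v\rangle_v$ of $H^1(\Gamma_S,(A/p^a)^*)$ kills the classes split by $k_2$. It is thus of the form $\psi\mapsto-\psi(g)(u)$, with $g\in\Gamma_{k_2}$ and $u$ a generator of $A/p^a$.

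Choose $q\notin S$ with $\varphi_q$ close to $g$. By (PT) there is a cocycle $t$ which, modulo $p^a$, induces $t_v$ on $S$, sends $\tau_q$ to $u$ and is unramified elsewhere. Its section maps onto $\Lambda_1$, because it is ramified at $q$.

Change $\varphi_q$ so that $t(\varphi_q)=0$ modulo $p^a$. Lift $\bar\rho_t$ by $\rho_v$ on $S$, by a pure lift killing $\varphi_q$ at $q$, and by unramified lifts elsewhere. At $q$ the image in $Y_0$ is generated by inertia and $\mathrm Nq\equiv1\bmod l|Y_0|$. So $B_1$ vanishes there.

This adelic lift of $\bar\rho_t$ is orthogonal to $B_1$, hence to $B(k_t)$. The induction hypothesis applies. ∎

## 4. Primes with prescribed linking invariants

Throughout this section we fix $2\le n\le c$ and a finite Galois extension $K'\supset K$ of $k$. We write $\Gamma',V',L',\mathcal N'$ for the objects attached to $K'$. Let $S'$ be a finite set containing the archimedean places, those dividing $m_0$ and those ramified in $K'$. Let $P_0\subset S'$ be a set of primes split in $K$ and prime to $m_0$.

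### 4.1. Diagrams

**Definition 4.1.** A *diagram of width $b$* is an ordered index set $J$, with $b$ slots for primes at each index, together with:

- labels, formed with $V'$, on the subsets $e$ with $2\le|e|\le n+1$;
- *marks* in $\bigoplus_{v\in P_0}H^1(k_v,L_e/m_n)$, formed with $V$, on the subsets with $|e|=n$.

An *edge* is a set with a nonzero label or mark. No edge may carry both, or properly contain another edge. A *face* is a set containing no edge.

We may apply (NR) to diagrams. Indeed, erasing the offending edges of $B$ does not affect its induced copies of $A$.

Let $\Delta_\nu$ consist of the multidegrees of degree $\le n$, supported on a face, which are multilinear or have degree $\le\nu$. Let $\mathcal U_\nu$ be the extension of $\mathcal N'_{\Delta_\nu}$ obtained by also keeping each marked multidegree $e$, projected from $V'$ to $V$. It has an extra central layer $L_e/m_n$ for each marked edge.

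**Definition 4.2.** A *realization of level $\nu$* fills the slots with distinct primes outside $S'$, split in $K'$. It also provides a cocycle $f:\Gamma_k\to\mathcal U_\nu$, unramified outside these primes and $S'$, satisfying the following conditions.

(R1) The class of $f$ is trivial on $S'\smallsetminus P_0$. On $P_0$ it is the sum of the marks.

(R2) For $q$ of index $j$, some conjugate of $f|_{\Gamma_q}$ sends $\tau_q$ to $x_j$. Let $\Phi_q$ be its value at $\varphi_q$. Then $\Phi_q^d=0$ whenever $d\neq0$, the set $\operatorname{supp}d\cup\{j\}$ is a face, and either $|d|\le\nu$ or $d$ is multilinear and does not involve $j$.

(R3) Let $e\ni j$ be an edge. If $e$ is labelled, then $\Phi_q^{e\smallsetminus j}$ is the contribution of its label. If $e$ is marked, this component vanishes under $V'\to V$.

Deleting indices gives a realization of the induced subdiagram.

**Proposition 4.3.** *For each $0\le\nu\le n$ there is a $b$ such that every diagram of width $b$ has a realization of level $\nu$.*

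### 4.2. Level zero

We take $b=1$ and add the indices in order. Suppose that $f$ realizes the diagram on the indices $i<j$, with primes $q_i$. Put $T=S'\cup\{q_i\}$.

The kernel $M$ of the deletion of $j$ is abelian, and it is a Galois module through $f$. We seek an extension of $f$ of the form $zf$, with $z:\Gamma_k\to M$ a cocycle.

Let $\mathfrak a_i\subset\mathbb Z[\Gamma_k]$ be the two-sided ideal generated by $\tau_{q_i}-1$. Let $\mathfrak a_*$ be generated by the $g-1$ with $g\in\Gamma_K$. On $M$, the ideal $\mathfrak a_i$ adds $i$ to the multidegree, and $\mathfrak a_*$ makes the leading components vanish under $V'\to V$.

To an edge $e\ni j$ attach the ideals $\mathfrak a_i$ for $i\in e\smallsetminus j$, and also $\mathfrak a_*$ if $e$ is marked. Then:
$$\text{the product of the ideals attached to $e$, in any order, kills $M$.}\tag{4.1}$$
Let $M_i$ be the sum of the images of $M$ under these products with $\mathfrak a_i$ omitted, for all edges containing $i$ and $j$. It is a submodule on which $\tau_{q_i}$ acts trivially.

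*Choice of a Frobenius element.* Put $\lambda=\prod_{e\ni j}\lambda_e$, where $\lambda_e\in\Gamma_k$ is a product of iterated commutators. Each commutator has one entry conjugate to $\tau_{q_i}$ for every $i\in e\smallsetminus j$. If $e$ is marked, it has a further innermost entry, conjugate to $\tau_v$ or $\varphi_v$ for some $v\in P_0$. The element $\lambda$ fixes $K'$, and it acts trivially on $M$ by (4.1).

For labelled $e$, choose $\lambda_e$ so that $f(\lambda_e)^{e\smallsetminus j}$ is the $j$-component of the label.

Let $a:\Gamma_T\to M^*$ be a cocycle, and expand $a(\lambda)$ by Fox calculus. The derivative of an iterated commutator with respect to one entry lies in a sum of products of the ideals of the other entries. Moreover,
$$a(ugu^{-1})=u\,a(g)+(1-ugu^{-1})a(u),$$
and the second term contributes nothing, by (4.1). Therefore
$$a(\lambda)(x_j)=\sum_i a(\tau_{q_i})(y_i)+\sum_{v\in P_0}\big(a(\tau_v)(y_v)+a(\varphi_v)(y'_v)\big).\tag{4.2}$$
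Here $y_i\in M_i$, the elements $y_v,y'_v$ lie in the marked layers, and none of them depends on $a$.

One commutator for a marked edge contributes to $y_v$ or $y'_v$ a unit multiple of a $\Gamma$-translate of a monomial $[x_{\gamma_1,i_1},[\dots,[x_{\gamma_{n-1},i_{n-1}},x_j]]]$. Such elements generate $L_e/m_n$. We can thus arrange that the last sum in (4.2) is minus the pairing of $a$ with the marks of the edges containing $j$.

*Choice of the prime.* Choose $q_j\notin T$ with $\varphi_{q_j}$ equal to $\lambda$ on $K'$, on the field of $f$, and on the fields of all classes in the finite group $H^1(\Gamma_T,M^*)$. We ask that $z$ be unramified outside $T\cup\{q_j\}$, and that:

- $z(\tau_{q_j})=x_j$;
- $z$ be trivial on $S'\smallsetminus P_0$, and given by the new marks on $P_0$;
- at $q_i$, the class of $z$ come from an unramified class in $M_i$.

By (PT), it suffices to test the classes $a$ orthogonal to the freedom allowed at each $q_i$. For these, $a(\tau_{q_i})$ kills $M_i$. Formula (4.2) shows that the total pairing is zero, so $z$ exists.

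*Verification.* Condition (R1) is clear. A new component at a prime of index $i\le j$ has a multidegree which, together with $i$, contains an edge. This gives (R2). The presence of $\mathfrak a_*$ gives (R3) for marked edges.

For a labelled edge $e\ni j$, project to the proper subsets of $e$, and apply (Rec) to the extension by $L'_e/m_{|e|-1}$. The only local obstructions are the $[x_i,\Phi_{q_i}^{e\smallsetminus i}]$. So these components form an element of the label group. Its $j$-component is the required one, and (T2) gives (R3).

### 4.3. Raising the level

Suppose that level $\nu<n$ is available in width $b$. Put $t=n!\,m_1$, so that
$$m_1\ \text{ divides }\ \binom ta\qquad(1\le a\le n).\tag{4.3}$$

Given a diagram $A$ of width $bt$, divide each index into a block of $t$ consecutive indices of width $b$. Distribute each label according to its slots, and put each mark on one set of representatives. This gives a diagram $A[t]$. Merging the blocks turns its realizations into realizations of $A$.

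*Step 1. Lifting to $\mathcal U_{\nu+1}$.* The kernel $Z$ is the sum of the $L'_d/m_{\nu+1}$ over the non-multilinear $d$ of degree $\nu+1$ supported on faces.

There are local lifts satisfying (R1) on $S'$. At a prime of index $j$, condition (R2) shows that any lift of $\Phi_q$ commutes with $x_j$. This gives a local lift there, which we may twist by unramified classes. By (Ob), the remaining obstruction is a character of $H^1(\Gamma_{S'},Z^*)$, with components $o_d$.

Colour each face by the $o_d$ having that face as support. The number of colours is independent of the diagram. By (NR), there is a realization of $A[t]$ in which faces of equal size have the same colour. After merging, each component of the obstruction is a sum of multiples of the numbers (4.3), and so vanishes.

Thus, after replacing $b$ by $bt$, every diagram has a realization of level $\nu$ lifted to $\mathcal U_{\nu+1}$.

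*Step 2. Correcting Frobenius.* Only the components $\Phi^d_q$ with $|d|=\nu+1$ remain, where $s=\operatorname{supp}d\cup\{j\}$ is a face of size at most $\nu+1$. They are Lie elements, since their lower components vanish. Colour $s$ by all of them.

Apply (NR) to all diagrams obtained from $A[t]$ by adding labels on $(\nu+2)$-sets lying inside blocks. Each of these can still be merged to $A$. Indeed, a multidegree above one in $\Delta_{\nu+1}$ either has degree at most $\nu+1$ or meets each block at most once. Its support therefore contains no added edge.

Let $q$ lie in the block of $j$. A remaining merged component which involves another block vanishes, by homogeneity and (4.3).

The component involving only $j$ equals $e_q$ plus the contributions of the added labels, where $e_q$ is determined by the colouring rule. By (4.3) again, $\sum e_q=0$ over the block. Lemma 2.3 supplies added labels with contributions $-e_q$. The corresponding copy merges to a realization of level $\nu+1$. This proves Proposition 4.3. ∎

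## 5. Embedding problems with free nilpotent kernel

Throughout this section we fix an index set $I$ and a finite set $Q$ of primes, with $\varphi_q$ acting trivially on $K$. For each $q\in Q$ we fix a word $w_q$ in the $x_i$.

Define a local cocycle $\alpha_q$ by $\tau_q\mapsto w_q$ and $\varphi_q\mapsto1$. It is defined in all our finite quotients of $\mathcal N$ as soon as $\mathrm Nq\equiv1\bmod m_0|\Gamma|$. For $v\notin Q$, let $\alpha_v$ be trivial. Let $S$ be a finite set containing $Q$, the archimedean places, those dividing $m_0$ and those ramified in $K$.

A *solution of level $n$* consists of a cocycle $f:\Gamma_k\to\mathcal N_n$ and a finite set $P=\bigsqcup P_i$ of primes outside $S$, split in $K$, with each $P_i$ nonempty. We require that:

- $f$ be cohomologous to $\alpha_v$ at each $v\in S$, and unramified outside $S\cup P$;
- for $q\in P_i$, the element $f(\tau_q)$ be conjugate to $x_i$, and $f(\varphi_q)=1$.

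**Theorem 5.1.** *There is an integer $l$, depending only on $c$, $m_0$ and a bound for $[K:k]$, with the following property. If $\mathrm Nq\equiv1\bmod l$ for all $q\in Q$, then a solution of level $c$ exists for every sufficiently large $S$.*

### 5.1. The first level

**Lemma 5.2.** *A solution of level $1$ exists.*

*Proof.* Work first in $V/2m_1$. By Shapiro's lemma, every character of $H^1(\Gamma_S,(V_i/2m_1)^*)$ has the form $a\mapsto a(g)(x_i)$ with $g\in\Gamma_K$.

By (PT) there is thus a $g_i\in\Gamma_K$ with the following property. If $\varphi_q$ agrees with $g_i$ on $K$ and on these classes, there is a cocycle $f_q$ in $V_i/2m_1$ with $f_q(\tau_q)=x_i$, unramified elsewhere outside $S$, and inducing the $i$-components of the $\alpha_v$. Call such a prime *special*. Replacing $g_i$ by $1$ and the local classes by $0$ gives *ordinary* primes. The *kind* of a prime records its index and which of the two it is.

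Choose primes successively. By multiplying the prescribed Frobenius by conjugates of inertia at earlier primes $q'$, we can give $f_{q'}(\varphi_q)$ any value. Apply (Rec) to $f_q\cup f_{q'}$. The pair $(f_{q'}(\varphi_q),f_q(\varphi_{q'}))$ is then an arbitrary element of a coset of the label group modulo $2m_1$, and the coset depends only on the kinds. Fix an origin in each coset. Every ordered graph with kinds and labels is now realized.

By (NR), we may assume that $f_q(\varphi_q)$ depends only on the kind of $q$. We do this simultaneously for all graphs with one special and three ordinary primes of each index.

For the graph with zero labels, put $f=\sum f_q$. Apply (Rec) to the group with moduli $(2m_1,m_1)$. By (T1), the total $\sum x_{i(q)}\otimes f(\varphi_q)$ is, modulo $m_1$, a sum of trees and elements $x_i\otimes x_i$. Remove the latter by replacing $\varphi_q$ with $\varphi_q\tau_q$ at special primes. Lemma 2.3 then gives a graph for which, after the same replacements, every $f(\varphi_q)$ vanishes modulo $m_1$. ∎

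### 5.2. Loose lifts

Let $n\ge2$, and take a solution of level $n-1$. A *loose lift* is a lift $f$ to $\mathcal N_n$ which is cohomologous to $\alpha_v$ on $S$ and unramified outside $S\cup P\cup P'$. Here $P'$ is a finite set of further primes split in $K$.

For $q\in P_i$, write $f(\tau_q)$ as a conjugate of $x_i$ times $z_q\in L_n/m_n$. For $q\in P'$, put $z_q=f(\tau_q)$. Let $f_1$ be the image of $f$ in $V/m_1$. The *total error* is
$$\varepsilon(f)=\sum_i\sum_{q\in P_i}x_i\otimes f(\varphi_q)-\sum_{q\in P'}f_1(\varphi_q)\otimes z_q\ \in\ (V\otimes L_n/m_n)_\natural .$$
The brackets of its terms are the local obstructions to lifting through $L_{n+1}/m_n$. By (Rec) and the right exactness of coinvariants,
$$\varepsilon(f)\ \text{ lies in the image of }D_n.\tag{5.1}$$

To construct loose lifts we pass to a larger field.

**Lemma 5.3.** *If the integers $\mathrm Nq-1$, for $q\in Q$, are sufficiently divisible, there is a finite Galois extension $\tilde K\supset K$ of $k$ such that:*

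*(1) the $\varphi_q$ for $q\in Q$ act trivially on $\tilde K$;*

*(2) every subgroup of $\mathrm{Gal}(\tilde K/k)$ of order at most $c$ maps into an archimedean decomposition group of $\Gamma$.*

*Both $[\tilde K:k]$ and the divisibility required are bounded in terms of $c$ and $[K:k]$.*

*Proof.* We first arrange that elements of prime order $p\le c$ map to $1$ or to a complex conjugation.

By the Grunwald–Wang theorem, there is a cyclic extension $k'/k$ of bounded degree, split at $Q$, with local degree divisible by $|\Gamma|(c!)^2$ at a nonempty set of primes containing the other ramified primes of $K$. Let $k''$ be its subfield of index $c!$.

Let $\sigma\in\Gamma$ have order $p$ and not be a complex conjugation. Restrict the character of $K/K^\sigma$ to $K^\sigma k''$. It lifts locally to $\mathbb Z/p^2$. At $Q$ this follows from the congruence, and at the other ramified primes from the local degrees. By the Hasse principle for $H^2(\cdot,\mathbb Z/p)$, it has a global lift $\psi_\sigma$. Twisting by a character of order $p$, we make $\psi_\sigma$ kill all conjugates of the $\varphi_q$.

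Take the Galois closure of the compositum of $K$, $k'$ and the fields of the $\psi_\sigma$. An element of order $p$ above $\sigma$ would fix $K^\sigma k''$, and its image under $\psi_\sigma$ would have order $p^2$. So no such element exists.

Repeat the construction $c+1$ times. Let $H$ be a subgroup of order at most $c$. Its part fixing $\sqrt{-1}$ contains no complex conjugation, so it dies after $c$ projections. The image of $H$ then has order at most $2$, and the last projection gives (2). ∎

**Lemma 5.4.** *The image over $K$ of a solution of level $n-1$ over $\tilde K$ has a loose lift.*

*Proof.* Put $Z=L_n/m_n$, and let $\tilde Z$ be its analogue over $\tilde K$. By Chebotarev's theorem, choose $P'$ so that every class of $H^1(\Gamma_S,Z^*)$ trivial on $P'$ is inflated from $\Gamma$.

Choose local lifts over $\tilde K$ at $T=S\cup P\cup P'$, cohomologous to $\alpha_v$ on $S$. Over $K$ we may twist their images freely at $P\cup P'$. By Lemma 2.2 we may also do so at the real places. It therefore suffices to show that $o(a)=0$ when $a$ is inflated from $\Gamma$ and trivial at the real places.

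By functoriality, it is enough that $a$ vanish in $H^1(k,\tilde Z^*)$. Decompose $\tilde Z$ according to the multiset of generators occurring in a monomial. The stabilizer $H$ of such a multiset acts freely on its support, so $|H|$ divides $n$. Thus $\tilde Z$ is a sum of modules induced from such subgroups.

By Lemma 5.3(2), the class $a$ is trivial on the inverse image of each $H$. Shapiro's lemma concludes the proof. ∎

### 5.3. Grafting

Let $f$ be a loose lift, and let $\rho:\Gamma_k\to\mathcal N_n\rtimes\Gamma$ be the associated homomorphism. Apply §4 with $K'$ the field of $\rho$, with $S'=S\cup P\cup P'$, and with $P_0=P\cup P'$.

Let $g$ be a realization of level $n$ of a diagram on $J$ whose edges have size at least $n$. The substitution
$$\theta:\ x_{\gamma,j}\longmapsto\rho(\gamma)\,x_j\,\rho(\gamma)^{-1}$$
is equivariant and preserves $J$-multidegrees in the tensor algebra. In $J$-degree $n$ it is the projection from $V'$ to $V$. So it maps $\mathcal U_n$ to the group $\mathcal N_n$ on $I\sqcup J$, modulo the layers of the labelled edges of size $n$.

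The *graft* is the cocycle $\theta(g)f$. It has the prescribed classes on $S$. On $P_0$ it is conjugate to $f$ times the marks. At a new prime, its inertia and Frobenius are conjugate to $x_j$ and $\theta(\Phi_q)$.

**Lemma 5.5.** *If a loose lift exists, then some solution of level $n-1$ has a loose lift whose total error is a sum of trees.*

*Proof.* By (5.1) and (T1), we may assume $n=2s-1$, with $s\geq2$. Adjoin indices $0,1,\dots,s-1$ to $I$, and choose generators $y_i=x_{\gamma_i,i}$ for $1\le i<s$. Put
$$A'=[y_2,[\dots,[y_{s-1},x_0]]],\qquad A=[y_1,A'].$$
It suffices to produce a loose lift with total error $\varepsilon(f)+h(A)$ modulo trees. Indeed, mapping the new indices to $I$ gives generators of the image of $D_n$ modulo trees.

*The diagram.* Take the index $1$ and three copies $J_a$, for $a\in\mathbb Z/3$, of $\{0,2,\dots,s-1\}$. Lift the $\gamma_i$ to $\Gamma'$, and let $A'_a$ be the copy of $A'$ on $J_a$. Label $\{1\}\cup J_a\cup J_{a+1}$ by
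$$\langle y_1,[A'_a,A'_{a+1}]\rangle,$$
placed on the first prime of each index.

Graft a realization, and identify the three copies. By antisymmetry, the contributions of the labels cancel at every prime. So we obtain a solution of level $n-1$.

It is lifted to level $n$ except in one multidegree $d_0$, the image of the three edges. The index $1$ occurs once in $d_0$, so $L_{d_0}$ is $\Gamma$-free. This layer has no inflated classes, and the proof of Lemma 5.4 completes the loose lift.

By (R2), the new terms of the total error have multidegree $d_0$ plus one index. By (5.1) they are trees, except in the multidegree $\delta=(2,\dots,2)$ on the new indices.

*Detecting $h(A)$.* Let $R$ be the crossed product by $\Gamma$ of the tensor algebra over $\mathbb F_2$ on the indices $1,\dots,s-1$, truncated in degrees $\ge n$. Let $u\mapsto\bar u$ be its anti-involution extending inversion of group elements.

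In degrees $\le n$, the part of the free group linear in the index $0$ is, modulo $2$, the free $R$-module on $x_0$. So the $V_0$-component of an error of multidegree $\delta$ gives an element of $R$ of degree $n-1$.

Let $w$ be a word containing one generator of each index $1,\dots,s-1$, and let $w^{\rm rev}$ be its reverse. Let $\xi_w$ denote the coefficient of $w^{\rm rev}w$, with trivial $\Gamma$-component.

Trees give elements $u+\bar u$ with $u$ of degree $n-1$, and $\xi_w$ kills these. The element $h(\mathrm{ad}(w)x_0)$ gives $w^{\rm rev}w$. Hence the $\xi_w$ determine our error modulo trees.

*The computation.* Identify the copies of the nonzero indices, but keep the copies $0_a$ of $0$ separate. The part of the realization linear in $0_a$ is a cocycle $g_a:\Gamma_k\to R$.

Every edge contains two copies of $0$. So (R1) and (R2) show that $g_a$ is locally trivial on $S'$ and at the primes of nonzero index. At a prime $q$ of index $0_a$, we have $g_a(\varphi_q)=0$, the value $g_a(\tau_q)$ is a group element $u_q$, and the other $g_{a'}$ are unramified.

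The element of $R$ that we seek is $\sum_{a\ne a'}H_{aa'}$, where
$$H_{aa'}=\sum_{q\text{ of index }0_a}u_q^{-1}g_{a'}(\varphi_q).$$
Apply (Rec) to $g_a\cup g_{a'}$ for the invariant pairing $(u,v)\mapsto\bar uv$. This gives $H_{a'a}=\overline{H_{aa'}}$.

Let $Y_i=y_i-1$. By (R2) and (R3), modulo degree $n-1$ we have
$$H_{a,a+1}\equiv u:=Y_{s-1}\cdots Y_2Y_1Y_2\cdots Y_{s-1}.$$
Thus $\xi_w$ takes the value $3\,\xi_w(u+\bar u)$ on our error.

Since $\bar Y_i=Y_i+Y_i^2+\cdots$, the element $u+\bar u$ is the sum of the words obtained by doubling one letter of $u$. So $\xi_w(u+\bar u)$ is $1$ for $w=Y_1\cdots Y_{s-1}$, and $0$ otherwise. The new error is therefore $h(A)$ modulo trees. ∎

**Lemma 5.6.** *If a loose lift has total error a sum of trees, then a solution of level $n$ exists.*

*Proof.* Choose a diagram $A_0$ without labels, and a map $\pi:J\to I$, as follows. The marked edges are disjoint. The images of the marks under $\pi$ sum to $-(z_q,f(\varphi_q))$ on $P$ and to $-(z_q,0)$ on $P'$, where a local class is given by its values on $(\tau_q,\varphi_q)$. This is possible because multilinear elements generate $L_n$ under substitution. Finally, add a set $J_0$ of isolated indices, with $n+2$ in each fibre of $\pi$.

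Consider all ways of adding labels on $(n+1)$-sets having at most one index outside $J_0$. As $n\geq2$, these sets contain no marked edge, so we obtain diagrams.

Apply (NR) to them. Colour a subset $e$ by all the $\Phi_q^d$ for which $\operatorname{supp}d$, together with the index of $q$, equals $e$. By (R2) and (R3), each graft is a loose lift on $I\sqcup J$. Its Frobenius at a new prime is $e_q$ plus the contributions of the labels, where $e_q$ is the value for $A_0$.

Consider the total error for $A_0$. Its part not involving $J$ is $\varepsilon(f)$. Every other multidegree that occurs contains a marked edge. Such a multidegree involves at least $n$ distinct indices and has degree $n+1$, so one index occurs exactly once. By (5.1) and (T1), the whole total error is a sum of trees.

Now apply $\pi$. The marks remove all errors at $P$ and all ramification at $P'$. So $\sum x_{\pi(q)}\otimes\pi(e_q)$, taken over the new primes, is a sum of trees. Lemma 2.3 gives labels cancelling every $\pi(e_q)$. Lift them to $V'$. The corresponding graft gives a solution of level $n$. ∎

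*Proof of Theorem 5.1.* Iterate Lemma 5.3 to obtain $K=K_c\subset\dots\subset K_1$, with $K_{n-1}=\tilde K_n$. The degrees are bounded, which determines $l$. Let $S$ contain the primes ramified in $K_1$.

Lemma 5.2 gives a solution of level $1$ over $K_1$. Lemmas 5.4, 5.5 and 5.6 turn a solution of level $n-1$ over $K_{n-1}$ into one of level $n$ over $K_n$. ∎

## 6. The main result

Throughout this section $F$, $N$, $\bar\rho$ and $E$ are as in §3. Let $C$ be a generating set of $N$, stable under conjugation by $F$ and under the cyclotomic action. Let $K_0/k$ be a finite Galois extension trivializing $\bar\rho$.

**Theorem 6.1.** *For each place $v$, let $\mathcal L_v$ be a set of local lifts of $\bar\rho$. Suppose that for almost all $v$ it contains the unramified lifts and, if $v$ splits in $K_0$, the pure lifts of type in $C$. Let $B_{\mathcal L}\subset H^2(E,\mu)$ consist of the classes vanishing on almost all $\mathcal L_v$.*

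*If $(\rho_v)\in\prod\mathcal L_v$ is orthogonal to $B_{\mathcal L}$, then for every finite set $S$ there is a lift $\rho$ of $\bar\rho$ such that:*

*(1) $\rho$ induces $\rho_v$ for $v\in S$;*

*(2) $\rho$ lies in $\mathcal L_v$ at every place;*

*(3) the image of $\rho$ contains $N$.*

*Proof.* Let $c\geq1$ bound the class of $N$, and put $m_c=2|F|$. Take $l$ from Theorem 5.1 for the degree bound $|F|\,[K_0(\mu_{m_0}):k]$. Put $k_1=K_0(\mu_{m_0l})$.

By Lemma 3.1, $B_{\mathcal L}$ is contained in $B(k_1)$, which is finite modulo constants. So we may replace almost all $\rho_v$ by unramified lifts. By Lemma 3.2, we may then assume that the family is orthogonal to $B(k_1)$. Enlarge $S$ to contain its ramification and the exceptional places of the hypothesis.

Proposition 3.3 gives a lift $\rho_0$ inducing $\rho_v$ on $S$. Its set $Q$ of other ramified primes is split in $k_1$, and $\rho_0(\varphi_q)=1$ for $q\in Q$.

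Let $K$ be the compositum of $K_0(\mu_{m_0})$ and the field of $\rho_0$, and let $I=C$. The substitution
$$x_{\gamma,i}\longmapsto\rho_0(\gamma)\,i\,\rho_0(\gamma)^{-1}$$
defines an equivariant homomorphism $\mathcal N_c\to N$, by the proof of Lemma 2.1. For $q\in Q$, choose a word $w_q$ with image $\rho_0(\tau_q)^{-1}$.

Apply Theorem 5.1 with a set of places containing $S\cup Q$. Let $f$ be the image in $N$ of the resulting solution, and put $\rho=f\rho_0$.

This lift is trivial at $Q$ and induces $\rho_v$ on $S$. It is pure of type in $C$ at the primes of $P$, and it is unramified elsewhere. Its image contains an $N$-conjugate of each element of $C$. These conjugates generate $N$, because $N$ is nilpotent. ∎

*Proof of Theorem 1.5.* Apply Theorem 6.1 with $N=F$, with $\mathcal L_v=\{\rho_v\}$ on $S$, and with $\mathcal L_v=\mathcal L_v(C)$ elsewhere. ∎

*Proof of Theorem 1.4.* Put $U=G/F$. Let $C$ be the union of $\{1\}$ and the inertia groups of $G\to U$ along the geometric boundary divisors of $X$. Let $N$ be the subgroup generated by $C$.

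By purity of the branch locus, $G/N\to U$ extends to an $F/N$-torsor over $X$. Let $x\in X(\mathbf A_k)^{\text{ét},\mathrm{Br}}$, and let $W=\prod W_v$ be a basic neighbourhood of $x$. The point $x$ lifts to a point $x'$ of a twist $X'$, by some $\bar\rho:\Gamma_k\to F/N$, with $x'$ orthogonal to $\mathrm{Br}(X')$.

Let $U'\subset X'$ be the inverse image of $U$. Its fundamental group is $E$. Over any extension $k'$ of $k$, the $G(k')$-orbits of $U'(k')$ correspond to the lifts of $\bar\rho$ with trivial class in $H^1(k',G)$. Let $\mathcal L_v$ consist of the lifts given by points of $U'(k_v)$ above $W_v$.

For almost all $v$, this set contains the unramified lifts, by Lang's theorem.

For each inertia group, choose a curve transverse to the corresponding divisor at a general point. After passing to an étale neighbourhood, the $F$-torsor on the punctured curve is induced from a Kummer covering $t^{1/e}$, where $t$ is a local parameter. Choose $K_0$ so that all these data are defined over it. For almost all $v$ split in $K_0$, the points where $t$ is a power of a uniformizer are integral on $X$. They give all pure lifts of type in $C$.

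By [H, Th. 2.1.1], a class in $\mathrm{Br}(U')$ which does not extend to $X'$ takes nonzero values at integral points of $X'$ for infinitely many $v$. So $B_{\mathcal L}$ maps into $\mathrm{Br}(X')$. It is finite modulo constants, and we may therefore move each $x'_v$ into $U'(k_v)$, above $W_v$, without losing orthogonality to it.

Theorem 6.1 gives a global lift lying in every $\mathcal L_v$. By the Hasse principle for $G$ [PR, Ch. 6], it comes from a point of $U'(k)$. Let $u\in U(k)$ be its image.

The open set $\{g\in G(\mathbf A_k):gu\in W\}$ is nonempty. By strong approximation [PR, Th. 7.12], it meets $G(k)\prod_{v\in S}G(k_v)$. This proves (1). Assertion (2) follows because $G(k_v)$ is connected at archimedean places. ∎
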